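\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\DD}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
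\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\hA}{\widehat A}
\newcommand{\hM}{\widehat{\mathcal M}_x}
\newcommand{\bphi}{\boldsymbol\varphi}

\title{$p$-adic families of eigenforms through critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We decide which classical eigenforms on a definite unitary group lie in a Coleman family of eigenforms, in any rank, under the Taylor--Wiles hypotheses and for generic crystalline Galois representations. Such a family exists if and only if the relative position of the refinement and the Hodge filtration is a product of distinct simple reflections. In particular the theorem of Hida and Coleman fails for unitary groups in three variables. On the other hand, every such eigenform, however critical, lies in a smooth family of the dimension of weight space in which classical forms are dense. The weight map of this family is generically finite, and we compute the dimension of its central fiber.
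\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the difference between deforming a system of Hecke eigenvalues and deforming an eigenform. By the work of Hida, Coleman and Coleman--Mazur \cite{Hid,Col,CM}, a cuspidal elliptic eigenform of finite slope is a member of an analytic family of eigenforms, parametrized by a finite cover of a neighborhood of its weight. For $\GL_2$ it is enough to deform the eigenvalues, as they determine the $q$-expansion. For groups of higher rank the eigenvalues still deform, and they are the points of an eigenvariety. The eigenforms themselves are linear forms on the fibers of a coherent sheaf $\cM$ on this eigenvariety, and there is no formal reason for such a linear form to extend to nearby fibers. Yet it is the eigenforms that carry periods and Fourier coefficients.

\medskip\noindent\textbf{Question A:} Does every classical eigenform of finite slope lie in a \emph{Coleman family}, that is, a family of eigenforms whose base is finite and surjective over a neighborhood of its weight?

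\medskip
One can also ask for less, and include the non-classical forms.

\medskip\noindent\textbf{Question B:} Which eigenforms of finite slope lie in a \emph{dominant} family, that is, a family of eigenforms whose weight map is generically submersive?

\medskip
Both questions are easy at points where $\cM$ is locally free. For definite unitary groups, Chenevier \cite{Che} treats the non-critical points, where the weight map is \'etale. For Siegel modular forms, Andreatta, Iovita and Pilloni obtain a family of eigenforms when the weight map is unramified \cite[Thm.~1.2]{AIP}. Bella\"iche \cite{Bel} showed that the eigencurve is smooth at critical points. In higher rank, the smoothness results of Breuil--Hellmann--Schraen \cite{BHS2} and Bergdall \cite{Ber} cover refinements that are only mildly critical. At the remaining points the eigenvariety is singular \cite[Thm.~1.2]{BHS3}, and Hellmann, Hernandez and Schraen \cite{HHS} proved that in three variables $\cM$ is not locally free there. Neither fact decides Question A, because a family may live on a single branch of the eigenvariety or on a ramified cover of it. To our knowledge, both questions were open at these points.

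We show that Question A has a negative answer.

\begin{theor}\label{thm:example}
There is a classical eigenform of finite slope on a definite unitary group in three variables, with irreducible Galois representation, which lies in no Coleman family of eigenforms.
\end{theor}

This is a case of an exact criterion in any rank, which we now state. Let $E/F$ be a CM extension of a totally real field, in which the places above $p$ split. Let $U$ be a unitary group in $n\geq2$ variables for $E/F$, compact at infinity and split at the places above $p$. Fix a tame level $K^p$, hyperspecial outside a finite set $S$ of split places, and a large finite extension $L$ of $\QQ_p$. The weight space $\cW$ has dimension $d=n[F:\QQ]$.

Let $x=(\rho,\delta)$ be a classical $L$-point of the eigenvariety. Here $\rho$ is the Galois representation, and $\delta$ is the product of a dominant algebraic character $\lambda$ and an unramified character. We assume throughout that
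\begin{equation}\label{hyp}
\left\{
\begin{array}{ll}
\bullet& p>2,\ \zeta_p\notin E,\text{ and $E/F$ is unramified;}\\
\bullet& \text{$U$ is quasi-split at every finite place;}\\
\bullet& \overline\rho\text{ is absolutely irreducible and }\overline\rho(\Gal_{E(\zeta_p)})\text{ is adequate;}\\
\bullet& \text{for $v|p$, $\rho_v$ is crystalline, and the eigenvalues $\phi_i$ of its linearized}\\
&\text{Frobenius satisfy $\phi_i/\phi_j\notin\{1,q_v\}$ for $i\neq j$.}
\end{array}\right.
\end{equation}
The first three items are the usual Taylor--Wiles hypotheses. We write $V$ for the space of overconvergent eigenforms with eigenvalues $x$, we write $V^{\rm cl}\subset V$ for the classical ones, and we put $m=\dim V^{\rm cl}$.

For each embedding $\tau:F\hookrightarrow L$, the $\tau$-part of the crystalline module of $\rho$ carries two flags. One is the refinement $(\cF_i)$ given by $\delta$, with $\dim\cF_i=i$. The other is the Hodge flag $(H^j)$, with $H^j$ of codimension $j$. Their relative position is the permutation $\sigma_\tau\in\mathfrak S_n$ such that
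\[\dim(\cF_i\cap H^j)=\#\{k>j\mid\sigma_\tau(k)\leq i\}.\]
Put $\sigma=(\sigma_\tau)_\tau$. The point $x$ is non-critical when $\sigma=1$, and it is \emph{very critical} at $\tau$ when $\sigma_\tau$ is the longest element $w_0$.

\begin{theor}\label{thm:coleman}
Assume \eqref{hyp} and let $0\neq\varphi\in V^{\rm cl}$. Then $\varphi$ lies in a Coleman family of eigenforms if and only if $\sigma$ is a product of pairwise distinct simple reflections.
\end{theor}

The ``if'' part also follows from \cite{BHS2}, and the new part is the converse. Very critical classical points satisfying \eqref{hyp} are constructed for $n=3$ in \cite[\S8]{HHS}, so Theorem \ref{thm:coleman} implies Theorem \ref{thm:example}.

The next result says what takes the place of the Coleman family. For $w\in\mathfrak S_n$ and $1\leq i<n$, put $r_i(w)=\#\{k>i\mid w(k)\leq i\}$. If $r_i(w)=1$, then $w\{1,\dots,i\}$ is obtained from $\{1,\dots,i\}$ by removing one element $a_i$ and adding one element $b_i$. Define
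\[c(w)=\#\{i\mid r_i(w)\geq1\}-\#\{(a_i,b_i)\mid r_i(w)=1\},\qquad c(\sigma)=\sum_\tau c(\sigma_\tau).\]
For instance $c(w_0)=n-2$ in $\mathfrak S_n$.

\begin{theor}\label{thm:family}
Assume \eqref{hyp} and let $0\neq\varphi\in V^{\rm cl}$. There is a dominant family of eigenforms $\bphi$ over a polydisc $\DD$ of dimension $d$, with $\bphi_0=\varphi$, such that:
\begin{enumerate}
\item the points $b$ at which $\bphi_b$ is classical and of small slope are Zariski dense in every polydisc around $0$;
\item the fiber of the weight map $\DD\to\cW$ has dimension $c(\sigma)$ at $0$;
\item if $m=1$, every dominant family through $\varphi$ is a pullback of $\bphi$, up to a unit and after completion at the base point.
\end{enumerate}
\end{theor}

For $m>1$ the universal family has $m-1$ further parameters, see Proposition \ref{prop:universal}. Thus Bella\"iche's smoothness theorem does extend to higher rank, provided that one deforms the eigenform and not only its eigenvalues. What is lost is finiteness over $\cW$.

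Theorem \ref{thm:family} answers Question B for classical forms. For the others the answer is different.

\begin{theor}\label{thm:rigid}
Assume \eqref{hyp} and one of the following:
\begin{enumerate}
\item $n\geq4$ and $x$ is very critical at some embedding;
\item $n\geq3$ and $x$ is very critical at two embeddings;
\item $c(\sigma)>0$ and $m\geq2$.
\end{enumerate}
Then the eigenforms in $V$ that lie in a dominant family are contained in a proper Zariski closed subset of $V$.
\end{theor}

The examples of \cite[\S8]{HHS} over $F=\QQ(\sqrt3)$, with $p$ split, satisfy the second condition.

Let us explain the proofs. We use the local model of the trianguline variety from \cite{BHS3} and the patching functor on the deformed category $\cO$ from \cite{HHS}. We first show that this functor sends the antidominant projective to a free module. For $n=3$ this is proved in \cite[\S7.5]{HHS} by means of Bezrukavnikov's functor. Our argument works for all $n$: it treats the points of codimension at most two by Soergel's theory, and the other points by induction on the codimension. It follows that the patched sheaf of eigenforms is a sum of copies of an explicit ideal.

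The main new ingredient is a smooth chart of the blow-up of this ideal. Let $\alpha_i$ be the difference of two consecutive weights, and let $f_i$ be the determinant that vanishes when $\cF_i$ meets $H^i$. The chart is obtained by adjoining the ratios
\[z_i=\alpha_i/f_i.\]
The classical eigenforms lie at $z=0$, and the $z_i$, together with the central weights, are formal coordinates on $\DD$. Whether a Coleman family exists then becomes a question of linear algebra.

The article is organized as follows. Section \ref{sec:local} constructs the chart. Section \ref{sec:global} defines families of eigenforms and states what we use from patching. The freeness theorem is proved in section \ref{sec:proj}, and the main results in section \ref{sec:main}.

\subsection*{Notations}

We put $G=\prod_\tau\GL_{n,L}$, with upper triangular Borel subgroup $B$ and Weyl group $W$. The Lie algebras of $G$, of $B$, of the diagonal torus and of the center are $\fg\supset\fb\supset\ft\supset\fz$. We identify $\ft$ with $\ft^*$, and roots with coroots. The roots are $\Phi\supset\Phi^+$, and the simple roots and reflections are $\alpha_i$ and $s_i$ for $i\in\Delta$. We order $\Delta=\coprod_\tau\{1,\dots,n-1\}$ lexicographically. Constructions of linear algebra are made in each factor of $G$, and we drop $\tau$ from the notation. For $w\in W$, let $\supp(w)$ be the set of $i$ such that $s_i$ occurs in a reduced expression of $w$. It is also the set of $i$ with $r_i(w)\geq1$.

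\section{Local models}\label{sec:local}

\subsection{Recollections}\label{sec:recoll}

Let $(\cF_i)$ be the standard flag of $D=L^n$. We write points of $G/B$ as decreasing flags $H=(H^j)$. For $w\in W$, let $C_w$ be the $B$-orbit of the flag $H^j=\langle e_{w(k)}\mid k>j\rangle$. So $C_1$ is the open cell, and $\overline{C_w}=\bigcup_{u\geq w}C_u$. Consider the scheme
\[X=\{(N,H)\in\fb\times G/B\mid N\text{ preserves }H\}.\]
Let $X_w^\circ$ be the reduced preimage of $C_w$ in $X$, and let $X_w$ be its closure. Let $\kappa,\kappa':X\to\ft$ send $(N,H)$ to the eigenvalues of $N$ on the $\cF_i/\cF_{i-1}$ and on the $H^{i-1}/H^i$, respectively.

We use the following facts from \cite[\S2]{BHS3}, where $G\times^BX_w$ is denoted by $X_{ww_0}$. The scheme $X$ is a reduced local complete intersection of dimension $\dim B$, and $\kappa$ is flat. The $X_w$ are its irreducible components. The open subset $X_w^\circ$ of $X_w$ is a vector bundle over $C_w$. On $X_w$ we have $\kappa'_i=\kappa_{w(i)}$.

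The boundary of a Schubert cell is the zero set of a section of a line bundle. Hence
\begin{equation}\label{eq:boundary}
X_w\setminus X_w^\circ\text{ is locally the zero set of one function on $X_w$, and it lies in }\textstyle\bigcup_{u>w}X_u.
\end{equation}

\subsection{A smooth chart}\label{sec:chart}

Let $\Omega\subset G/B$ be a non-empty affine open subset on which the bundles $D/H^i$ are trivialized. Let $f_i\in\cO(\Omega)$ be the determinant of $\cF_i\to D/H^i$, and put $f=\prod_{i\in\Delta}f_i$. The $f_i$ are Pl\"ucker coordinates, and $f$ defines the reduced divisor $\Omega\setminus C_1$. The adjugate of $\cF_i\to D/H^i$ gives an endomorphism
\[N_i=N_i(H):D\longrightarrow D/H^i\longrightarrow\cF_i\subset D.\]
On $C_1$ it is $f_i$ times the projector onto $\cF_i$ along $H^i$. These projectors and $\fz$ span the stabilizer of the two flags. By density, $N_i$ preserves both flags everywhere on $\Omega$, and its diagonal is $(f_i,\dots,f_i,0,\dots,0)$, with $i$ entries $f_i$. We get a morphism
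\[\mu:Y=\Omega\times\mathbb A^\Delta\times\fz\longrightarrow X_1|_\Omega,\qquad(H,z,\zeta)\longmapsto\Big(\zeta+\sum_iz_iN_i(H),\,H\Big),\]
which is an isomorphism where $f\neq0$. Writing $\alpha_i$ for $\alpha_i\circ\kappa$, we have on $Y$
\begin{equation}\label{eq:weights}
\alpha_i=z_if_i,\qquad\zeta=\kappa_n.
\end{equation}
So $\cO(Y)$ is the subring of $\cO(X_1|_\Omega)[1/f]$ generated over $\cO(X_1|_\Omega)$ by the $z_i$. The non-empty fibers of $\mu$ are translates of the vector spaces
\[K_H=\Big\{(z,\zeta)\ \Big|\ \zeta+\sum_iz_iN_i(H)=0\Big\}.\]
Endomorphisms of a similar kind, built from exterior powers of $D$, are used by Breuil and Ding \cite{BD} for a different purpose.

\begin{lemma}\label{lem:fiber}
Let $H$ be a point of $\Omega\cap C_w$, over any extension of $L$.
\begin{enumerate}
\item The space $K_H$ has dimension $c(w)$. On it, $\zeta=0$ and $z_i=0$ for $i\notin\supp(w)$.
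\item If $i$ is the largest element of $\supp(w)$, then $N_i(H)\neq0$.
\item We have $c(w)=0$ if and only if $w$ is a product of distinct simple reflections. In this case $\mu$ is an isomorphism over a neighborhood of $H$ in $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $N_i$ are $B$-equivariant up to non-zero scalars, so we may assume that $H$ is the coordinate flag in $C_w$. The second assertion of (1) follows from \eqref{eq:weights}. The map $\cF_i\to D/H^i$ has corank $r_i=r_i(w)$. If $r_i\geq2$, its adjugate is zero. If $r_i=1$, then $N_i$ is a non-zero multiple of the elementary matrix in position $(a_i,b_i)$. This proves (1). As $|r_i-r_{i+1}|\leq1$, with $r_n=0$, the index in (2) has $r_i=1$. This proves (2).

Suppose that $w$ is a product of distinct simple reflections, and write this product as $w's_iw''$. Both $w'$ and $w''$ preserve $\{1,\dots,i\}$, so $r_i=1$ and $(a_i,b_i)=(w'(i),w'(i+1))$. These are the roots attached to the letters of a reduced word, so they are distinct. Hence $c(w)=0$.

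Conversely, suppose that $c(w)=0$. Then all $r_i$ are at most $1$ and the pairs $(a_i,b_i)$ are distinct. Consider an inversion: $j<k$ and $a=w(k)<b=w(j)$. If $b<j$ then $r_{j-1}\geq2$, and if $k<a$ then $r_k\geq2$. If $b=j$, then $j$ is a fixed point with $r_j\geq1$, and the indices $j-1$ and $j$ give the same pair. If $a=k$, the same holds for $k-1$ and $k$. All four cases are excluded, so there is an $i$ with $\max(a,j)\leq i<\min(b,k)$, and then $(a,b)=(a_i,b_i)$. The length of $w$ is therefore at most $\#\supp(w)$, and $w$ is a product of distinct simple reflections.

Finally, if $K_H=0$, then over a neighborhood of $H$ the map $\mu$ embeds $Y$ as a subbundle of $\fb\times\Omega$. Its image is closed and is dense in $X_1$, so it equals $X_1$ over this neighborhood.
\end{proof}

Let $\mathcal I\subset\cO(X|_\Omega)$ be the ideal of $\bigcup_{w\neq1}X_w$. It is the radical of $(f)$. As $X$ is reduced, $\mathcal I$ maps isomorphically onto an ideal of $\cO(X_1|_\Omega)$.

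\begin{prop}\label{prop:chart}
We have $\mathcal I\subset f\cO(Y)$. If $\Theta\subset\Delta$ is a set of pairwise orthogonal simple roots, then $f\prod_{i\in\Theta}z_i\in\mathcal I$.
\end{prop}

In particular, $Y$ is the chart of the blow-up of $\mathcal I$ on which $f$ generates $\mathcal I$.

\begin{proof}
An element of $\mathcal I$ vanishes on the reduced divisor $f=0$ of the smooth variety $Y$, so it is divisible by $f$. For the second assertion, consider the function
\[h=\prod_{i\in\Theta}\frac{\alpha_i(\kappa)+\alpha_i(\kappa')}2\ \prod_{i\notin\Theta}f_i\]
on $X|_\Omega$. On $X_1$ it equals $f\prod_{i\in\Theta}z_i$. Let $w\neq1$. If some $i\in\supp(w)$ is not in $\Theta$, then $f_i$ vanishes on $X_w$. Otherwise $w$ is a product of commuting reflections $s_i$ with $i\in\Theta$, and for each of them $\alpha_i(\kappa')=-\alpha_i(\kappa)$ on $X_w$. In both cases $h$ vanishes on $X_w$.
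\end{proof}

\subsection{Points of codimension at most two}

For a point $\fp$ of the scheme $\ft$, let $\Phi_\fp$ be the set of roots that vanish at $\fp$, and let $W_\fp$ be its Weyl group. We say that $w\in W$ is \emph{$\fp$-minimal} if $w^{-1}(\Phi_\fp\cap\Phi^+)\subset\Phi^+$. Each coset $W_\fp u$ has a unique $\fp$-minimal element.

\begin{lemma}\label{lem:codim2}
Let $\fq\in X_w$ be a point of codimension at most $2$, and let $\fp=\kappa(\fq)$. If $w$ is $\fp$-minimal, then $X_w$ is regular at $\fq$.
\end{lemma}

\begin{proof}
Let $G'$ be the Levi subgroup with roots $\Phi_\fp$, and mark the objects attached to $G'$ with a prime. As $\kappa$ is flat, $G'$ has semisimple rank at most $2$.

We work over the open subset of $\ft$ where the roots outside $\Phi_\fp$ are invertible. There the conjugation map $B\times\fb'\to\fb$ is smooth and surjective. For $N\in\fb'$, the projectors onto the blocks of $G'$ are polynomials in $N$, so a flag preserved by $N$ is fixed by the center of $G'$. Hence $X\times_\fb\fb'$ is a disjoint union of copies of $X'$, indexed by $W_\fp\backslash W$. Minimality of $w$ means that $C_w$ meets the corresponding copy of $G'/B'$ in its open cell. So it suffices to show that $X'_1$ is regular at every point of codimension at most $2$ at which $\kappa$ is central.

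By Lemma \ref{lem:fiber}(3), $X'_1$ is smooth unless $G'$ has a factor $\GL_3$. We may therefore assume that $G'=\GL_3$, and then the same lemma shows that $X_1'$ is smooth away from the closed cell of $G'/B'$, which is a point. The map $X'_1\to\fb'$ is proper and birational, and it is finite over the regular matrices. So it is an isomorphism over them. At a singular point with $\kappa$ central, $N$ is thus the sum of a scalar and a non-regular nilpotent matrix. Such points form a set of dimension at most $3$, whereas $\dim X'_1=6$.
\end{proof}

\section{Global construction}\label{sec:global}

\subsection{Families of eigenforms}

Let $\Pi$ be the completed cohomology of $U$ of tame level $K^p$, localized at $\overline\rho$. Let $J$ be Emerton's Jacquet module \cite{Em} of its locally analytic vectors, and let $J'$ be the dual of $J$. Let $T$ be the diagonal torus of $U(F\otimes\QQ_p)$ and $T_0$ its maximal compact subgroup, so that $\cW$ is the space of characters of $T_0$. The algebra $\TT$ generated over $L$ by $T$ and by the Hecke operators outside $S$ acts on $J$.

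The space $J'$ is the space of global sections of a coherent sheaf $\cM$, whose schematic support is the eigenvariety $\cE$ (see \cite{BHS1}). The weight map $\cE\to\cW$ is locally finite. We write $\hM$ for the completed stalk of $\cM$ at $x$. It is dual to the generalized eigenspace of $x$ in $J$, and $V=\Hom_{\widehat\cO_{\cE,x}}(\hM,L)$. The image of $\TT$ in $\widehat\cO_{\cE,x}$ is dense.

Let $A$ be the local ring of $\ft$ at $0$. Sending a character to its derivative minus $\lambda$ identifies the completed local ring of $\cW$ at the weight of $x$ with $\hA$.

\begin{defin}
Let $\cB$ be an affinoid $L$-algebra which is a domain. A \emph{family of eigenforms} over $\Sp\cB$ is a continuous linear map $\bphi:J'\to\cB$ such that
\begin{itemize}
\item $\bphi\circ h=\psi(h)\bphi$ for all $h\in\TT$, where $\psi:\TT\to\cB$ is a character that is continuous on $T$;
\item the specialization $\bphi_b\in J\otimes_Lk(b)$ is non-zero for every $b\in\Sp\cB$.
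\end{itemize}
The restriction of $\psi$ to $T_0$ defines the weight map $\Sp\cB\to\cW$. The family is \emph{dominant} if this map is submersive at some smooth point. It is a \emph{Coleman family} if this map is finite and surjective onto an affinoid open subset of $\cW$.
\end{defin}

Coleman families are dominant, since we are in characteristic $0$.

\begin{lemma}\label{lem:formal}
Let $\bphi$ be a dominant family, let $b$ be a point with $\bphi_b\in V\otimes k(b)$, and let $\widehat\cB$ be the completion of $\cB$ at $b$. Then $\psi$ and $\bphi$ induce a local homomorphism $\widehat\cO_{\cE,x}\to\widehat\cB$ and an $\widehat\cO_{\cE,x}$-linear map $\hM\to\widehat\cB$ lifting $\bphi_b$. Moreover $\widehat\cB$ is torsion free over $\hA$.
\end{lemma}

\begin{proof}
Modulo any power of $\fm_b$, the family is a generalized eigenvector for $x$. So $\bphi$ extends to a continuous map $\hM\to\widehat\cB$. Choose $e\in\hM$ such that $\bphi(e)$ is a unit. The continuous map $a\mapsto\bphi(ae)/\bphi(e)$ on $\widehat\cO_{\cE,x}$ agrees with $\psi$ on the dense image of $\TT$. Hence it is a ring homomorphism for which $\bphi$ is linear.

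The ring $\widehat\cB$ is reduced, and the differentials of the $d$ weight coordinates are linearly independent at each of its generic points. If a power series in these coordinates vanishes on a component of $\Spec\widehat\cB$, then so do all its partial derivatives. The series is therefore zero.
\end{proof}

\subsection{The patching functor}

Let $\widetilde\cO$ be the deformed category $\cO$ with integral weights, as in \cite[\S2.3]{HHS}. Its objects are the finitely generated, locally $\fb$-finite $U(\fg)\otimes A$-modules that are direct sums of weight spaces, each finite free over $A$. It has a block decomposition and a duality $(-)^\vee$. We write $\widetilde M(\nu)$ for the deformed Verma module of highest weight $\nu$, and we put $M_w=\widetilde M(w\cdot\lambda)$ and $C=A\otimes Z(\fg)$. The usual Verma and simple modules are $M(\nu)$ and $L(\nu)$.

The next statement collects all that we use from patching. It holds for every $n$.

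\begin{theor}[\cite{BHS3,HHS}]\label{thm:patch}
Assume \eqref{hyp}. There are a point $H_x\in C_\sigma(L)$, a power series ring $R$ over the completed local ring of $X$ at $(0,H_x)$, and elements $y=(y_1,\dots,y_t)$ of $\fm_R$, with $\dim R=t+d$. There is also an exact functor $\cM_\infty$, from finite extensions of integral objects of the category $\cO$ to finite $R$-modules, with the following properties.
\begin{enumerate}
\item The formula $\cM_\infty(M)=\varprojlim_k\cM_\infty(M/\fm_A^kM)$ defines an exact functor on $\widetilde\cO$. Its values are finite free over $\hA[[y]]$, hence maximal Cohen--Macaulay over $R$, and $\cM_\infty(M)/\fm_A^k=\cM_\infty(M/\fm_A^kM)$.
\item The action of $C$ on $\cM_\infty(M)$ given by functoriality comes from a homomorphism $C\to R$, which is $\kappa^*$ on $A$.
\item The ring $R_w=R\otimes_{\cO_X}\cO_{X_w}$ is zero or a domain. Both $\cM_\infty(M_w)$ and $\cM_\infty(M_w^\vee)$ are $R_w$-modules, of generic rank $m$ if $R_w\neq0$.
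\item The module $\cM_\infty(L(\lambda))$ is free of rank $m$ over the quotient $R^{\rm cr}$ of $R$ defined by $N=0$.
\item We have $\cM_\infty(M_1)/(y)=\hM$, and $R$ acts on it through a surjection of $\hA$-algebras $R\to\widehat\cO_{\cE,x}$. The quotient $\cM_\infty(L(\lambda))/(y)$ of $\hM$ is the dual of $V^{\rm cl}$.
\end{enumerate}
\end{theor}

Here $R$ is the patched quasi-trianguline deformation ring, with a choice of basis of the de Rham module added. Its local model is \cite[\S3]{BHS3}, see also \cite[\S4.2]{HHS}. The $y_j$ are the patching variables of \cite{CEGGPS} and the variables describing the basis. The functor and (1) are in \cite[\S6.1, \S6.2]{HHS}, (2) is in \cite[\S6.3]{HHS}, and (3), (4) are in \cite[\S6.4, \S7.1]{HHS}.

In (4), the ring $R^{\rm cr}$ is regular of dimension $t$. It is equal to the crystalline quotient of $R$, which is a quotient of it of the same dimension. Assertion (5) follows from \cite[\S3.4, \S5.2, \S6.2]{HHS}. For its last sentence, note that $R$ acts on $\cM_\infty(L(\lambda))/(y)$ through the Hecke algebra outside $S$, which is semisimple on classical forms.

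The morphism $\Spec R\to X$ is regular. In particular $R$ is reduced and Cohen--Macaulay, and $R_w$ is regular above the regular points of $X_w$.

\section{The antidominant projective}\label{sec:proj}

Let $\eta=(n-1,\dots,1,0)_\tau$, and let $P$ be the summand of $\widetilde M(-\eta)\otimes L(\lambda+\eta)$ in the block of $\lambda$. It has a filtration in which each $M_w$ occurs once and $M_1$ is a submodule. Its reduction $P/\fm_AP$ is the projective cover of $L(w_0\cdot\lambda)$.

For $M$ in this block, $\Hom(P,M)$ is the weight space of weight $-\eta$ in the summand of $M\otimes L(\lambda+\eta)^*$ in the block of $-\eta$. So every map $P/\fm_AP\to M/\fm_AM$ lifts to $P$. Dual Verma modules in the block have cosocle $L(w_0\cdot\lambda)$. By Nakayama's lemma we can thus fix exact sequences in $\widetilde\cO$
\[0\longrightarrow P_w\longrightarrow P\longrightarrow M_w^\vee\longrightarrow0.\]
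Let $\fc_w$ be the kernel of the character $C\to A$ through which $C$ acts on $M_w$ and on $M_w^\vee$.

\begin{lemma}\label{lem:soergel}
Let $\fp$ be a prime of $A$ and let $w$ be $\fp$-minimal. The kernel of the surjection
\[\cM_\infty(P)/\fc_w\cM_\infty(P)\longrightarrow\cM_\infty(M_w^\vee)\]
is killed by an element of $A\setminus\fp$.
\end{lemma}

\begin{proof}
Let $k$ be an algebraic closure of the residue field of $\fp$, and let $\xi\in\ft(k)$ be the corresponding point. The weight $\nu=w\cdot\lambda+\xi$ has integral root system $\Phi_\fp$, and it is regular and dominant because $w$ is $\fp$-minimal. The image of $\fc_w$ generates the maximal ideal $\mathfrak a\subset Z(\fg)_k$ of its central character.

Let $P'$ be the summand of $P\otimes_Ak$ at $\mathfrak a$. It is projective in the category $\cO$ over $k$, since $M(-\eta+\xi)$ is. It has a Verma flag in which each $M(v\cdot\nu)$ with $v\in W_\fp$ occurs once. So $P'$ is the antidominant projective of the block of $\nu$, and it is self-dual \cite[\S7.16]{Hum}.

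Put $\mathbb V=\Hom(P',-)$. By Soergel's Endomorphismensatz and Struktursatz \cite{Soe}, the functor $\mathbb V$ to $Z(\fg)_k$-modules is fully faithful on the projectives of this block. The module $M(\nu)$ is projective, and $\mathbb VM(\nu)$ is one-dimensional. For any projective $Q$ of the block we get
\[\dim\Hom(Q,P'[\mathfrak a])=\dim\Hom(Q/\mathfrak aQ,P')=\dim\mathbb VQ/\mathfrak a\mathbb VQ=\dim\Hom(Q,M(\nu)).\]
So $P'[\mathfrak a]$ has the character of $M(\nu)$, and so does its dual $P'/\mathfrak aP'$. The surjection $P'/\mathfrak aP'\to M(\nu)^\vee$ is therefore bijective.

As $M_w^\vee$ is free over $A$, this means that $P''=P_w/\fc_wP$ satisfies $P''\otimes_Ak=0$. By Nakayama's lemma for the weight spaces, and since $P''$ is finitely generated, some $a\in A\setminus\fp$ kills $P''$. Generators of $\fc_w$ give a map $P^{\oplus r}\to P_w$ with cokernel $P''$. The kernel in the statement is the cokernel of $\cM_\infty(P)^{\oplus r}\to\cM_\infty(P_w)$. Its reduction modulo $\fm_A^j$ is $\cM_\infty(P''/\fm_A^jP'')$, which is killed by $a$ for all $j$. We conclude by Krull's intersection theorem.
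\end{proof}

\begin{theor}\label{thm:free}
The $R$-module $\cP=\cM_\infty(P)$ is free of rank $m$.
\end{theor}

\begin{proof}
The module $\cP$ is maximal Cohen--Macaulay, and the filtration of $P$ shows that it has rank $m$ at every minimal prime. We prove that $\cP_\fq$ is free by induction on the height of the prime $\fq$. Let $u\in W$ be such that $\fq$ lies above $X_u^\circ$.

\emph{Height at most $2$.} Let $\fp$ be the prime of $A$ below $\fq$, and let $w$ be the $\fp$-minimal element of $W_\fp u$. The ideal $\fc_u$ kills the faithful $R_u$-module $\cM_\infty(M_u)$, so it maps into $\fq$. The central characters of $M_u$ and $M_w$ agree modulo $\fp$, so $\fc_w$ maps into $\fq$ as well. By Lemma \ref{lem:soergel},
\[\cP_\fq/\fc_w\cP_\fq\simeq\cM_\infty(M_w^\vee)_\fq.\]
This module is non-zero, so $\fq\in\Spec R_w$. The ring $R_{w,\fq}$ is regular by Lemma \ref{lem:codim2}, and the maximal Cohen--Macaulay module on the right is then free of rank $m$ over it. Thus $\cP_\fq$ is generated by $m$ elements. As $R_\fq$ is reduced and $\cP_\fq$ has rank $m$ at all minimal primes, $\cP_\fq$ is free.

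\emph{Height at least $3$.} By induction, $\cP$ is a vector bundle of rank $m$ on the punctured spectrum $\mathcal U$ of $R_\fq$. The ring $R_{u,\fq}$ is regular, so $\cM_\infty(M_u^\vee)_\fq$ is free of rank $m$ over it. Lifting a basis to $\cP_\fq$, we get a map $\iota:R_\fq^m\to\cP_\fq$. Let $\mathcal D\subset\mathcal U$ be the zero locus of $\det\iota$. We claim that $\mathcal D$ does not meet $\Spec R_{w,\fq}$ for any $w$, and we argue by descending induction on $w$ in the Bruhat order.

For $w=u$, at each point of $\mathcal U\cap\Spec R_{u,\fq}$ the map $\cP\to\cM_\infty(M_u^\vee)$ induces a surjection between two fibers of dimension $m$. So $\iota$ is bijective on the fiber there.

Let $w\neq u$ and $R_{w,\fq}\neq0$. This ring is a catenary domain of dimension at least $3$. By \eqref{eq:boundary}, the complement of $X_w^\circ$ in its spectrum is the zero set of some $h\in\fq$. If $\mathcal D$ met $\Spec R_{w,\fq}$, the closure of the intersection would have dimension at least $2$, because $\mathcal D$ is locally defined by one equation. It would then meet $\{h=0\}$ at a point of $\mathcal U$. This point lies in $\mathcal D\cap\Spec R_{w',\fq}$ for some $w'>w$, contrary to the induction hypothesis. This proves the claim.

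So $\iota$ is an isomorphism over $\mathcal U$. Its source and target have depth at least $2$, hence it is an isomorphism.
\end{proof}

From now on $\Omega$ is a neighborhood of $H_x$, and $I=\mathcal IR$, viewed as an ideal of $R_1$.

\begin{cor}\label{cor:ideal}
There is an isomorphism $\cM_\infty(M_1)\simeq I^{\oplus m}$.
\end{cor}

\begin{proof}
The module $\cM_\infty(P/M_1)$ is maximal Cohen--Macaulay and is supported on the components with $w\neq1$. So it has no non-zero element killed by $\ker(R\to R_1)$. It follows that $\cM_\infty(M_1)$ is the submodule of $\cP\simeq R^m$ killed by this kernel. As $R$ is reduced, the annihilator of the kernel in $R$ is the ideal of the union of the other components, which is $\mathcal IR$.
\end{proof}

\section{Main results}\label{sec:main}

\subsection{The deformation ring of a classical eigenform}

Put $\overline R=R_1/(y)$. The module $\hM\simeq(I/yI)^{\oplus m}$ has full support over $\overline R$ and is finite over $\hA$. So $\overline R/\fm_A\overline R$ is artinian, and $\overline R$ is finite over $\hA$.

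By flat base change from section \ref{sec:chart}, we have the ring
\[R'=R_1\otimes_{\cO(X_1|_\Omega)}\cO(Y)=R_1[z_i\mid i\in\Delta]\subset R_1[1/f].\]
The $d$ elements $(z,\zeta)$ form a regular sequence in $R'$. They cut out the zero section of $Y$, so $R'/(z,\zeta)=R^{\rm cr}$. Let $\fn\subset R'$ be the preimage of the maximal ideal of $R^{\rm cr}$, and define
\[\Lambda=R'_\fn/(y).\]

\begin{prop}\label{prop:regular}
The ring $\Lambda$ is regular of dimension $d$, with regular system of parameters $(z,\zeta)$. Moreover $\dim\Lambda/\fm_A\Lambda=\dim\Lambda/\fm_R\Lambda=c(\sigma)$.
\end{prop}

\begin{proof}
By (4) and (5) of Theorem \ref{thm:patch}, we have $R^{\rm cr}/(y)=L$. So $y$ is a regular system of parameters of $R^{\rm cr}$, and $(y,z,\zeta)$ is one of $R'_\fn$. This proves the first assertion.

The ideals $\fm_A\Lambda$ and $\fm_R\Lambda$ have the same radical, since $\overline R$ is finite over $\hA$. The ring $\Lambda/\fm_R\Lambda$ is the local ring at $0$ of $\mu^{-1}(0,H_x)=K_{H_x}$, which has dimension $c(\sigma)$ by Lemma \ref{lem:fiber}.
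\end{proof}

A priori, some $f_i$ could vanish identically on $\Spec\Lambda$. We exclude this by a dimension count, which also applies to the strata that we need later. Number the elements of $\Delta$ as $1,\dots,d_0$ in increasing order. For $0\leq k\leq d_0$, put
\[\Lambda_k=\Lambda/(z_1,\dots,z_k),\qquad\hA_k=\hA/(\alpha_1,\dots,\alpha_k).\]
Both are regular of dimension $d-k$.

\begin{prop}\label{prop:dominant}
The map $\hA_k\to\Lambda_k$ is injective and induces a finite extension of fraction fields.
\end{prop}

\begin{proof}
Let $\fq$ be the kernel of $\overline R\to\Lambda_k$. It determines a point $H\in C_w(k(\fq))$ for some $w$. Put $\Theta=\{i\in\supp(w)\mid i>k\}$. By \eqref{eq:weights}, we have $\alpha_i\in\fq$ for $i\leq k$ and for $i\in\Theta$. As $\overline R$ is finite over $\hA$, this gives
\[\dim\overline R/\fq\leq d-k-\#\Theta.\]
The domain $\Lambda_k$ is a localization of an algebra of finite type over $\overline R/\fq$. Its generic point lies in a translate of $K=K_H\cap\{z_1=\dots=z_k=0\}$ over $k(\fq)$. The dimension inequality yields
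\[d-k=\dim\Lambda_k\leq\dim\overline R/\fq+\dim K.\]
By Lemma \ref{lem:fiber}(1), $K$ is a subspace of $\mathbb A^\Theta$. If $\Theta\neq\emptyset$, it is a proper subspace by Lemma \ref{lem:fiber}(2), and the two inequalities contradict each other.

So $\Theta=\emptyset$, $K=0$ and $\dim\overline R/\fq=d-k$. Hence the finite map $\hA_k\to\overline R/\fq$ is injective, and $\Lambda_k$ has the same fraction field as $\overline R/\fq$.
\end{proof}

We now locate the classical forms. By Proposition \ref{prop:chart}, division by $f$ defines a surjection
\[I^{\oplus m}\longrightarrow(R')^{\oplus m}\longrightarrow(R^{\rm cr})^{\oplus m}.\]
As $f\neq0$ in $R^{\rm cr}$ and $I[1/f]=R_1[1/f]$, the module $I^{\oplus m}\otimes R^{\rm cr}$ has generic rank $m$. So our surjection gives its maximal torsion free quotient. By Theorem \ref{thm:patch}(4), the same is true of $\cM_\infty(M_1)\to\cM_\infty(L(\lambda))$. The two quotients therefore agree.

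Fix $0\neq\varphi\in V^{\rm cl}$. Changing the isomorphism of Corollary \ref{cor:ideal} by an element of $\GL_m(L)$, we may assume that
\[\varphi(h_1,\dots,h_m)=h_1/f\bmod\fn.\]
Let $\Lambda^+$ be the localization of $\Lambda[v_2,\dots,v_m]$ at the origin, put $v_1=1$, and define
\[\bphi^{\rm un}:\hM\longrightarrow\Lambda^+,\qquad(h_1,\dots,h_m)\longmapsto\sum_jv_j\,h_j/f.\]
The ring $\Lambda^+$ is regular, and it is torsion free over $\hA$ by Proposition \ref{prop:dominant}.

\begin{prop}\label{prop:universal}
Let $\overline R\to\cB'$ be a local homomorphism of local rings, with $\cB'$ torsion free over $\hA$. Let $\bphi':\hM\to\cB'$ be an $\overline R$-linear map that lifts a non-zero multiple of $\varphi$. Then there is a unique local homomorphism of $\overline R$-algebras $\Lambda^+\to\cB'$ that carries $\bphi^{\rm un}$ to a unit multiple of $\bphi'$.
\end{prop}

\begin{proof}
On $X_1\cap X_w$ we have $\kappa_i=\kappa_{w(i)}$ for all $i$. So the product of the positive roots vanishes on $X_1\cap\{f=0\}$, and $f$ divides a power of this product in $R_1$. It follows that $f$ is not a zero divisor in $\cB'$.

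Let $e_j\in I^{\oplus m}$ have entry $f$ in place $j$ and $0$ elsewhere. Normalize $\bphi'$ by $\bphi'(e_1)=1$. We must send $v_j$ to $\bphi'(e_j)$, which lies in $\fm_{\cB'}$ for $j\geq2$. For $h\in I^{\oplus m}$ we have $fh=\sum_jh_je_j$, so
\[\bphi'(h)=\sum_j\bphi'(e_j)\,h_j/f\quad\text{in }\cB'[1/f].\]
By Proposition \ref{prop:chart} we can take $h=(z_if,0,\dots,0)$, and then $\varphi(h)=0$. This shows that the map $R'\subset R_1[1/f]\to\cB'[1/f]$ sends $z_i$ to $\bphi'(h)\in\fm_{\cB'}$. It therefore induces a local homomorphism $\Lambda\to\cB'$, which is the only one over $\overline R$. The displayed formula finishes the proof.
\end{proof}

\subsection{Coleman families}

\begin{proof}[Proof of Theorem \ref{thm:coleman}]
Suppose that $\varphi=\bphi_b$ for a Coleman family $\bphi$ over $\Sp\cB$. The completion $\widehat\cB$ at $b$ has dimension $d$ and is finite over $\hA$. Lemma \ref{lem:formal} and Proposition \ref{prop:universal} give a local homomorphism of $\hA$-algebras $\widehat\Lambda\to\widehat\cB$. It is finite, and $\widehat\Lambda$ is a domain of dimension $d$, so it is injective. Hence $\widehat\Lambda$ is finite over $\hA$. By Proposition \ref{prop:regular} we get $c(\sigma)=0$, and by Lemma \ref{lem:fiber}(3), $\sigma$ is a product of distinct simple reflections.

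Conversely, suppose that $\sigma$ is such a product. By Lemma \ref{lem:fiber}(3) we have $R'=R_1$, so $I=fR_1$ and $\overline R=\Lambda$. Thus $\cE$ is smooth of dimension $d$ at $x$, and $\cM$ is free near $x$. Choose a connected smooth affinoid neighborhood $\mathcal V$ of $x$ on which $\cM$ is free and which is finite and surjective over an affinoid open subset of $\cW$. Lift $\varphi$ to a surjection $\cM(\mathcal V)\to\cO(\mathcal V)$. Its composite with $J'\to\cM(\mathcal V)$ is a Coleman family through $\varphi$.
\end{proof}

\subsection{The smooth family}\label{sec:smooth}

We return to an arbitrary $\sigma$. Choose an affinoid neighborhood $\mathcal V$ of $x$ that is finite over a connected affinoid open subset $\cW'\subset\cW$. Let $\mathcal Z\to\mathcal V$ be the analytification of the Proj of
\[\Sym_{\cO(\mathcal V)}\cM(\mathcal V)\,\big/\,(\cO(\cW')\text{-torsion}).\]
Its fiber $\mathcal Z_x$ is a closed subscheme of the projective space of lines in $V$.

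\begin{lemma}\label{lem:Z}
The line of $\varphi$ is a point of $\mathcal Z$, and the completed local ring of $\mathcal Z$ there is $\widehat{\Lambda^+}$. The line of any eigenform in $V$ that lies in a dominant family is a point of $\mathcal Z_x$.
\end{lemma}

\begin{proof}
A torsion free module is a filtered union of submodules of free modules. So passing to the quotient by torsion commutes with the flat base change $\cO(\cW')\to\hA$. Moreover $\widehat\cO_{\cE,x}$ is a direct factor of $\cO(\mathcal V)\otimes_{\cO(\cW')}\hA$. Over $\widehat\cO_{\cE,x}$, our graded algebra thus becomes the quotient of $\Sym\hM$ by its $\hA$-torsion.

A linear map from $\hM$ to an algebra without $\hA$-torsion extends to this quotient. Applied to the maps of Lemma \ref{lem:formal} and to $\bphi^{\rm un}$, this shows that the lines in question are points of $\mathcal Z_x$. The local ring of the Proj of this quotient at the line of $\varphi$ is torsion free over $\hA$, and it has the universal property of Proposition \ref{prop:universal}. So it is $\Lambda^+$.
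\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
By Lemma \ref{lem:Z}, the space $\mathcal Z$ is smooth at the $L$-point given by $\varphi$. Choose analytic functions near this point that agree with $v_2,\dots,v_m$ to first order. A small neighborhood of the point in their zero locus is a polydisc $\DD$ of dimension $d$, and $\widehat\Lambda\to\widehat\cO_{\DD,0}$ is an isomorphism of $\hA$-algebras. A trivialization of the tautological line bundle gives a family of eigenforms $\bphi$ over $\DD$ with $\bphi_0=\varphi$.

By Proposition \ref{prop:dominant}, the module $\Omega^1_{\Lambda/\hA}$ is torsion. So the Jacobian of the weight map is not identically zero, and $\bphi$ is dominant. Assertion (2) is Proposition \ref{prop:regular}, and (3) follows from Lemma \ref{lem:formal} and Proposition \ref{prop:universal}.

It remains to prove (1). The weight map need not be open at $0$, so we approach $0$ along the strata $\Lambda_k$. After shrinking $\DD$, there are smooth closed subspaces
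\[\DD=\DD_0\supset\DD_1\supset\dots\supset\DD_{d_0}\]
whose completed local rings at $0$ are the $\widehat\Lambda_k$. Indeed, suppose that $\DD_k$ has been constructed. The analytic function $\alpha_{k+1}$ on it is non-zero by Proposition \ref{prop:dominant}, and $z_{k+1}$ is one of its prime factors in $\widehat\Lambda_k$. An irreducible convergent power series remains irreducible as a formal power series, by Artin approximation \cite{Art}. So the ideal $(z_{k+1})$ has an analytic generator, which defines $\DD_{k+1}$.

View the weight map as a map to $\ft$ that sends $0$ to $0$. It sends $\DD_k$ to the subspace $\ft_k=\{\alpha_1=\dots=\alpha_k=0\}$, and $\DD_k\to\ft_k$ is generically \'etale by Proposition \ref{prop:dominant}. There is a subgroup $\Gamma$ of finite index in the weight lattice such that each $\nu\in\Gamma$ is the coordinate of the algebraic character $\lambda+\nu$ of $T_0$. The set $\Gamma\cap\ft_k$ is Zariski dense in every polydisc of $\ft_k$ that it meets.

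We claim that the points of $\DD_k$ with weight in $\Gamma$ are Zariski dense in every small polydisc of $\DD_k$ around $0$. For $k=d_0$ this holds because $\DD_{d_0}\to\ft_{d_0}$ is \'etale at $0$: by \eqref{eq:weights}, both sides have coordinates $\zeta$. Assume the claim for $k+1$. Arbitrarily near $0$, we can then find a point $b\in\DD_{k+1}$ with weight in $\Gamma$, at which $\DD_{k+1}\to\ft_{k+1}$ is \'etale, and which lies on no other component of $\{\alpha_{k+1}=0\}\subset\DD_k$. The point $b$ is isolated in its fiber under $\DD_k\to\ft_k$. So this map is finite and flat from small neighborhoods of $b$ onto polydiscs around the weight of $b$. The claim for $k$ follows.

In the last step, $k=0$, we may keep only the $\nu\in\Gamma$ for which all $\alpha_i(\nu)$ exceed a given constant, since these are still Zariski dense in every polydisc that meets $\Gamma$. The eigenvalue of an element of $T$ is a unit on $\DD$, so its valuation is constant. If the constant is large, the eigenforms at the points that we obtain have small slope, and they are classical by \cite[Thm.~4.4.5]{Em}.
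\end{proof}

\subsection{Eigenforms that lie in no dominant family}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Put $c=c(\sigma)$ and $K=K_{H_x}$. By Lemma \ref{lem:Z} and Proposition \ref{prop:regular}, the scheme $\mathcal Z_x$ has dimension $c+m-1$ at the line of $\varphi$. It contains the lines of all eigenforms that lie in dominant families. As projective space is irreducible, it suffices to prove that $\dim V>c+m$.

By Corollary \ref{cor:ideal}, we have $\dim V=m\dim I/\fm_RI$. Division by $f$ gives a linear map
\[I/\fm_RI\longrightarrow R'/\fm_RR'=\cO(K).\]
By Proposition \ref{prop:chart}, its image contains the constants and the linear forms on $K$. Hence $\dim V\geq m(c+1)$, which exceeds $c+m$ in case (3).

If $n\geq3$ and $\sigma_\tau=w_0$, then in the factor $\tau$ both $N_1(H_x)$ and $N_{n-1}(H_x)$ are non-zero multiples of the elementary matrix in position $(1,n)$. So neither $z_1$ nor $z_{n-1}$ vanishes identically on $K$. In cases (1) and (2) we thus find orthogonal simple roots $\alpha_i$ and $\alpha_j$ such that $z_iz_j$ is a non-zero quadratic form on $K$. It lies in the image by Proposition \ref{prop:chart}. Hence $\dim V\geq m(c+2)>c+m$.
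\end{proof}

\end{document}
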